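\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Certifying RIP is sum-of-squares-hard for every wide matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random matrix $\Phi\in\R^{n\times p}$ has the Restricted Isometry Property (RIP) for sparsity $s$ of order $n/\log p$. No explicit matrix is known to match this. Certifying RIP is hard in the worst case and is believed to be hard for random matrices, but neither fact limits a matrix which is designed to be easy to analyze.

We prove a lower bound which applies to every matrix with sufficiently many columns. If $p\ge n^{130/\epsilon}$ and $s\ge n^{2/3+\epsilon}$, then every sum-of-squares certificate of RIP has degree $n^{\Omega(\epsilon)}$ and size $p^{n^{\Omega(\epsilon)}}$. For matrices of coherence $\mu$ the same holds as soon as $s\ge\mu n^{1+\epsilon}$. Thus for wide matrices of nearly optimal coherence the square root bottleneck is the true limit of short certificates. We also obtain a superpolynomial lower bound for every RIP matrix in the regime $n=\Theta(\log^2p)$, $s=\Theta(\sqrt n)$, which Gamarnik showed to be Ramsey-hard. The results are unconditional.
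\end{abstract}

\section{Background}
Let $\Phi\in\R^{n\times p}$ have unit norm columns $u_1,\ldots,u_p$. It is called $(s,\delta)$-RIP, where $\delta\in(0,1)$, if the Gram matrix of every $s$ columns is within $\delta$ of the identity in operator norm. Its coherence is $\mu=\max_{i\ne j}|\langle u_i,u_j\rangle|$. Random matrices are RIP with $n=O(s\log p)$ rows~\cite{FR}, and Tao~\cite{Tao} asked for deterministic matrices of comparable quality. The elementary criterion $(s-1)\mu\le\delta$ stops at $s=O(\sqrt n)$, because $\mu\ge 1/(2\sqrt n)$ whenever $p\ge 2n$. Bourgain et al.~\cite{BDFKK} passed this bottleneck by a small power, for $p$ slightly larger than $n$, by finding cancellation in the Gram matrix of an incoherent family. K\"ummerle and Mixon~\cite{KM} recently reached $s=n^{2/3-o(1)}$ for $p=n^{1+o(1)}$. They also showed that arguments which see only the absolute values of the Gram matrix cannot pass the exponent $2/3$.

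Two kinds of explanation have been offered for the difficulty. The first concerns certification. It is NP-hard in the worst case~\cite{BDMS}, and for random matrices there is evidence of hardness from the Planted Clique Problem~\cite{KZ,WBP} and from low degree polynomials~\cite{DKWB}. Sum-of-squares lower bounds are known for the closely related sparse PCA problem with Gaussian data~\cite{MW,PR}. None of this constrains someone who is free to choose the matrix. Whether special structure can help in problems of this type is a central question of Guth's survey~\cite{Guth}.

The second explanation, due to Gamarnik~\cite{Gam}, does apply to every matrix. An RIP matrix with $s\ge2\sqrt n+1$ yields a three-coloring of the complete graph on $p$ nodes with monochromatic cliques of size at most $2n$. For $n=O(\log^2p)$ no explicit coloring of this quality is known. However, explicit colorings with cliques of size $\log^{O(1)}p$ are now available~\cite{Li}. So the reduction gives no obstacle when $n$ is a large power of $\log p$, or a power of $p$.

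In this paper we give an obstacle which applies to every sufficiently wide matrix, in the polynomial as well as the polylogarithmic regime. It concerns sum-of-squares proofs, the standard formalization of arguments by Cauchy--Schwarz, moment and eigenvalue estimates, and semidefinite relaxations. Such proofs can see the signs in the Gram matrix. We show that once $p$ is a large power of $n$, this does not take them past $n^{2/3}$, nor past $\sqrt n$ for incoherent matrices, unless they are exponentially long.

The closest result in spirit is that of Lauria et al.~\cite{LPRT}, who showed that no graph has a short resolution proof that its homogeneous sets have logarithmic size. See also~\cite{KY} for a degree four sum-of-squares lower bound for the Paley graph. Our proof uses the method of Barak et al.~\cite{BHKKMP}, who factor a moment matrix along minimum vertex separators and correct for overlaps recursively. Separators with two kinds of vertices appear in~\cite{GJJPR,PR}. These works control the factors by norm bounds for random matrices. Here there is no randomness to use. We choose the moments and the costs of the separators so that no norm bounds are needed. The moment matrix then has a formal square root, and the error of truncating it can be bounded entry by entry, using only the coherence.

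\section{Certificates}
Let $\cS$ be the set of $z\in\{0,1\}^p$ with exactly $s$ ones. A \emph{certificate of order $s$} for $\Phi$ is a finite list of real multilinear polynomials $f_1,f_2,\ldots$ such that
\begin{equation}\label{eq:cert}
2s-\|\Phi z\|_2^2=\sum_k f_k(z)^2\qquad\text{for all }z\in\cS .
\end{equation}
Its \emph{degree} is the largest degree of the $f_k$, and its \emph{size} is the number of distinct monomials appearing in them. The coefficients are unrestricted.

This asks for much less than a proof of RIP. In the usual sum-of-squares formulation one derives $\|\Phi x\|_2^2\le1+\delta$ from the axioms $z_i^2=z_i$, $x_iz_i=x_i$, $\|x\|_2^2=1$ and $\sum_i z_i\le s$ (or $=s$). Substituting $x=z/\sqrt s$ with $z\in\cS$ turns any such derivation into a certificate, with no larger degree and at most one more monomial.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $\epsilon\in(0,1/2)$, let $n\ge n_0(\epsilon)$, $p\ge n^{130/\epsilon}$ and $s\le n$, and let $\Phi\in\R^{n\times p}$ have unit norm columns and coherence $\mu$. Suppose that either
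\begin{enumerate}
\item[(a)] $s\ge\mu n^{1+\epsilon}$, or
\item[(b)] $\Phi$ is $(s,\delta)$-RIP and $s\ge n^{2/3+\epsilon}$.
\end{enumerate}
Then every certificate of order $s$ has degree greater than $n^{c\epsilon}$ and size at least $p^{n^{c\epsilon}/2}$.
\end{theorem}

\begin{theorem}\label{thm:polylog}
There is an absolute constant $c>0$ such that if $\Phi\in\R^{n\times p}$ is $(s,\delta)$-RIP and $\ell$ is an integer with
\[
1\le\ell\le c\min\left\{s,\ \frac{\log p}{\log^2n},\ \Big(\frac{s^{3/2}\log p}{n\log n}\Big)^{1/2}\right\},
\]
then every certificate of order $s$ has degree greater than $\ell$ and size at least $p^{\ell/2}$.
\end{theorem}

Both theorems apply to complex matrices, by regarding the columns as vectors in $\R^{2n}$.

Part (a) is essentially sharp when $\mu=n^{-1/2+o(1)}$. This covers polynomial phase vectors of bounded degree and, with high probability, Gaussian, Rademacher and random partial Fourier matrices with $\log p=n^{o(1)}$. Indeed, on $\cS$ we have
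\[
2s-\|\Phi z\|_2^2=s-s(s-1)\mu+\sum_{i\ne j}\big(\mu-\langle u_i,u_j\rangle\big)(z_iz_j)^2,
\]
which is a certificate of degree two if $(s-1)\mu\le1$.

In the regime of~\cite{Gam}, Theorem~\ref{thm:polylog} gives size at least $p^{(\log p)^{1/4-o(1)}}$. Together the theorems show that \emph{no} family of RIP matrices with $n=O(s\log p)$ has certificates of polynomial size, provided $p\ge n^{650}$ and $s\ge(\log\log p)^3$. To see this, use Theorem~\ref{thm:main}(b) with $\epsilon=1/5$ when $s\ge\log^{10}p$, and Theorem~\ref{thm:polylog} otherwise.

We begin the proofs with two reductions. Setting variables to zero turns a certificate for $\Phi$ into one for a column submatrix. If we keep $\lfloor\sqrt p\rfloor$ random columns, a monomial of degree greater than $\ell$ survives with probability at most $p^{-\ell/2}$. Hence if every such submatrix requires degree greater than $\ell$, then $\Phi$ requires degree greater than $\ell$ and size at least $p^{\ell/2}$.

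Next, as in~\cite{KM}, RIP implies $\sum_j\langle u_i,u_j\rangle^2\le\delta^2<1$, where $j$ runs over any $s-1$ indices other than $i$. So each column has inner product of magnitude at least $(s-1)^{-1/2}$ with fewer than $s-1$ others. A greedy choice retains a $1/s$ fraction of the columns and has coherence at most $2/\sqrt s$. For large $n$ this reduces (b) to (a).

Put $J=\lceil20/\epsilon\rceil$ and note that $6J+2\le130/\epsilon$. It remains to prove the degree bound of Theorem~\ref{thm:main}(a) for $p=n^{3J}$, and the degree bound of Theorem~\ref{thm:polylog} for $\mu\le2/\sqrt s$. In the latter case the reductions leave at least $p^{1/3}$ columns, which affects only $c$.

Write $z_A=\prod_{i\in A}z_i$ and $(x)_j=x(x-1)\cdots(x-j+1)$. Let $m=2\ell$ and suppose $m\le s\le p-m$. By Gottlieb's theorem~\cite{Got}, the monomials $z_S$ with $|S|=m$ are linearly independent on $\cS$. They span all functions of degree at most $m$, since on $\cS$
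\begin{equation}\label{eq:hom}
z_R=\binom{s-m+j}{j}^{-1}\sum_{S\supseteq R,\ |S|=m}z_S\qquad\text{if }|R|=m-j .
\end{equation}
Thus positive weights $\pi(S)$ on the $m$-element sets define a linear functional $\pE$ on these functions by $\pE z_S=\pi(S)$. Let $\mathbf S$ be a random set with law proportional to $\pi$. Let $\rho(\pi)$ be the expectation of $\langle u_i,u_j\rangle$ for a random pair of distinct elements $i,j$ of $\mathbf S$. By (\ref{eq:hom}),
\begin{equation}\label{eq:marg}
\frac{\pE z_R}{\pE1}=\frac{(s)_{|R|}}{(m)_{|R|}}\Pr(R\subseteq\mathbf S),\qquad
\frac{\pE\|\Phi z\|_2^2}{\pE1}=s+s(s-1)\rho(\pi).
\end{equation}
Applying $\pE$ to (\ref{eq:cert}), we see that no certificate of degree at most $\ell$ exists if
\begin{equation}\label{eq:goal}
\rho(\pi)>\frac1{s-1}\qquad\text{and}\qquad \pE f^2\ge0\ \text{ for all }f=\sum_{|A|=\ell}f_Az_A .
\end{equation}

Our weights will be close to those of a Gibbs measure. For $\lambda>0$ put $t_{ij}=\lambda\langle u_i,u_j\rangle$ and $t(S)=\sum_{i<j,\ i,j\in S}t_{ij}$. The following variant of Welch's bound is where the dimension $n$ enters.

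\begin{proposition}\label{prop:mean}
Let $1\le\lambda\le n$, $2\le m\le p/2$, $\kappa=m^2\lambda\mu$ and $\pi_0(S)=e^{t(S)}$. For every integer $d\ge1$,
\[
\rho(\pi_0)\ge\frac{\lambda}{n+d}-12e^{2\kappa}\Big(\frac{\kappa^d}{d!}+\frac{\lambda^d}{p}\Big).
\]
\end{proposition}

\begin{proof}
Order $\mathbf S$ at random and condition on all but two of its elements. The remaining pair $i\ne j$ has law proportional to $\nu_i\nu_je^{t_{ij}}$, where $\nu$ is a probability vector with $\max_i\nu_i\le2e^\kappa/p$. We may assume $2e^\kappa/p\le1/2$, as otherwise the claim is trivial.

Let $G=\langle u_i,u_j\rangle$ for independent $i,j$ with law $\nu$, and let $P_k(w)=\sum_i\nu_i\langle w,u_i\rangle^k$. Use the inner product on polynomials in which the monomials $w^\alpha$ are orthogonal with squared norms $\alpha!$, so that $\partial_r$ is adjoint to multiplication by $w_r$. Then $\|P_k\|^2=k!\,\E G^k$, and in particular $\E G^k\ge0$. Since the $u_i$ are unit vectors, $\Delta P_{k+2}=(k+2)(k+1)P_k$. Therefore
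\[
(k+2)(k+1)\|P_k\|^2=\sum_r\langle\partial_rP_{k+2},w_rP_k\rangle\le\sqrt{(k+2)(n+k)}\,\|P_{k+2}\|\,\|P_k\| ,
\]
that is, $\E G^{k+2}\ge\frac{k+1}{n+k}\E G^k$. With $E_d(x)=\sum_{k<d}x^k/k!$ and $\tau=\lambda/(n+d)\le1$ this gives
\[
\E\big[GE_{d+1}(\lambda G)-\tau E_d(\lambda G)\big]\ge0 .
\]
The event $i=j$ contributes at most $e\lambda^d\max_i\nu_i$. Outside it $|\lambda G|\le\kappa/4$, and both Taylor polynomials are within $e^{\kappa/4}\kappa^d/d!$ of $e^{\lambda G}$. Hence
\[
\E\big[(G-\tau)e^{\lambda G};\ i\ne j\big]\ge-2e^{\kappa/4}\kappa^d/d!-2e^{\kappa+1}\lambda^d/p .
\]
Divide by $\E[e^{\lambda G};\ i\ne j]\ge e^{-\kappa/4}/2$ and average over the conditioning.
\end{proof}

\section{Construction}\label{sec:con}
We now prove Theorem~\ref{thm:main}(a). Recall that $J=\lceil20/\epsilon\rceil$ and $p=n^{3J}$. Set
\[
\theta=n^{-\epsilon/2},\quad\lambda=\frac{n^{1+\epsilon/2}}{s},\quad q=\frac{4s}{p},\quad
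\ell=\lceil n^{c\epsilon}\rceil,\quad D=a\ell,\quad T=aD,
\]
where $a=\lceil600J/\epsilon\rceil$. Since $\mu\ge1/(2\sqrt n)$, we have $s\ge n^{1/2+\epsilon}/2$. For large $n$,
\begin{equation}\label{eq:par}
|t_{ij}|\le\theta\ \ (i\ne j),\qquad 1\le t_{ii}=\lambda\le n\theta,\qquad(4n)^{2/J}\le\theta^{-1/2},\qquad\theta^a\le p^{-100}.
\end{equation}
We take $c$ so small, and $n$ so large, that $T^C\le1/\theta$ for each of the finitely many absolute constants $C$ needed below.

For a loopless multigraph $H$ on $[p]$ with multiplicities $H_{ij}$, let $t^H=\prod_{i<j}t_{ij}^{H_{ij}}/H_{ij}!$ and let $V(H)$ be its set of non-isolated vertices. Call $H$ \emph{admissible for} $R\subseteq[p]$ if it has at most $T$ edges and every vertex of $V(H)\setminus R$ has degree at least $J$. Define a linear functional on all functions on $\{0,1\}^p$ by
\begin{equation}\label{eq:L}
\cL(z_R)=\sum_{H\text{ admissible for }R}t^H\,q^{|V(H)\cup R|}.
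\end{equation}
The graphs inside $R$ reproduce the Gibbs weight. The other graphs contribute very little, but they are what allows the moment matrix to be factored. Put $Z=\sum_iz_i$ and $y=Z/(4s)-1$.

\begin{proposition}\label{prop:local}
If $|S|=m$, then $\cL(z_S)=q^m\big(e^{t(S)}+O(n^{-3})\big)$. If $j\ge1$ and $|R|+j\le T$, then $|\cL(y^jz_R)|\le\theta^{j/7}$.
\end{proposition}

\begin{proof}
Let $|R|\le T$. An admissible graph with $b$ edges has $v\le2b/J$ vertices outside $R$. By (\ref{eq:par}), summing over such graphs gives
\begin{equation}\label{eq:count}
\sum_H|t^H|\,q^{|V(H)\setminus R|}\le\sum_{v\le2b/J}(pq)^v(2T)^{2b}\theta^b\le(8T^2\theta^{1/2})^b\le\theta^{b/3}.
\end{equation}
For the first claim, the graphs inside $S$ give the Taylor polynomial of $e^{t(S)}$ of degree $T$, and $|t(S)|\le\theta^{1/2}$. All other admissible graphs have at least $J$ edges. The total error is $O(\theta^{J/3})=O(n^{-3})$.

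For the second claim, note that the contribution of a fixed $H$ to $\cL$ is $t^H$ times a tensor product of functionals of one variable, $f\mapsto qf(1)+\eta_if(0)$. Here $\eta_i$ is $1-q$, $-q$ or $0$ according as the degree of $i$ in $H$ is zero, positive but less than $J$, or at least $J$. Each of these functionals has magnitude at most $q$ on $(z_i-q)^k$ for $k\ge1$ and on $z_i(z_i-q)^k$ for $k\ge0$. The first vanishes on $z_i-q$.

Expand $y^jz_R=(4s)^{-j}\sum_{i_1,\ldots,i_j}z_R\prod_k(z_{i_k}-q)$. For a given term let $P$ and $P'$ be the sets of indices outside $R$ which appear once, and more than once. Only graphs admissible for $R\cup P\cup P'$ with $P\subseteq V(H)$ contribute, and they have at least $|P|/2$ edges. By (\ref{eq:count}), $\cL$ has magnitude at most $2q^{|P|+|P'|}\theta^{|P|/6}$ on this term. There are at most $T^j$ patterns of equalities among $i_1,\ldots,i_j$ and the elements of $R$, each realized by at most $p^{|P|+|P'|}$ tuples. Since $|P'|\le(j-|P|)/2$ and $4s\ge1/\theta$, the total is at most $2T^j\theta^{j/6}\le\theta^{j/7}$.
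\end{proof}

Let $\|g\|_1$ be the sum of the absolute values of the coefficients of a multilinear polynomial $g$. This norm is submultiplicative for functions on $\{0,1\}^p$. The main step is the following statement, proved in Section~\ref{sec:pos}.

\begin{proposition}\label{prop:pos}
If $g$ has degree at most $2D$, then $\cL(g^2)\ge-p^{-9D}\|g\|_1^2$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We must pass from the cube, where $Z$ is close to $4s$, to the slice $\cS$. We claim that for $i\le\ell$ and $g$ of degree at most $\ell$,
\begin{equation}\label{eq:card}
\cL\big((Z-s)_i\,g^2\big)\ge-p^{-10\ell}\|g\|_1^2 .
\end{equation}
Write $(Z-s)_i=(3s)_i\,h(y)$, where $h(y)=\prod_{k<i}(1+\beta_ky)$ and $\beta_k=4s/(3s-k)\le2$. The function $\sqrt h$ is analytic and bounded by $2^{\ell/2}$ for $|y|<1/2$, so its $j$-th Taylor coefficient has magnitude at most $2^{\ell/2+j}$. Let $P$ be its Taylor polynomial of degree $D$. Then $h-P^2=\sum_{D<j\le2D}h_jy^j$ with $|h_j|\le8^j$. Also $\|P(y)\|_1\le p^D$, because $\|y\|_1\le p/4$. Propositions~\ref{prop:local} and~\ref{prop:pos} give
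\[
\cL\big(h(y)g^2\big)\ge-\Big(p^{-7D}+\sum_{j>D}8^j\theta^{j/7}\Big)\|g\|_1^2 .
\]
The sum is at most $\theta^{D/8}\le p^{-12\ell}$, and $(3s)_i\le p^\ell$. This proves (\ref{eq:card}).

Let $\cL'(g)=\cL(g)+p^{-5\ell}g(1,\ldots,1)$ and choose the weights $\pi(S)=\cL'(z_S)$. By Proposition~\ref{prop:local}, $\pi(S)=q^m\pi_0(S)(1+O(n^{-3}))$. Proposition~\ref{prop:mean}, with $d=J$ and $\kappa\le\theta^{1/2}$, gives
\[
\rho(\pi)\ge\frac{\lambda}{n+J}-O(n^{-3})\ge\frac{n^{\epsilon/2}}{2s}>\frac1{s-1}.
\]

It remains to check positivity in (\ref{eq:goal}). For $|R|=m-j$, equation (\ref{eq:hom}) and Vandermonde's identity give
\[
\pE z_R=\cL'\Big(z_R\,\frac{(Z-m+j)_j}{(s-m+j)_j}\Big)=\sum_{i\le j}\binom ji\frac{\cL'\big((Z-s)_i\,z_R\big)}{(s-m+i)_i}.
\]
Apply this to $R=A\cup B$ with $|A|=|B|=\ell$, so that $j=|A\cap B|$. For $f=\sum_{|A|=\ell}f_Az_A$ and $f^C=\sum_{A\supseteq C}f_Az_A$ we obtain
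\[
\pE f^2=\sum_{i=0}^{\ell}\ \sum_{|C|=i}\frac{\cL'\big((Z-s)_i\,(f^C)^2\big)}{(s-m+i)_i}.
\]
By (\ref{eq:card}), the contribution of $\cL$ is at least $-p^{-10\ell}\sum_C\|f^C\|_1^2\ge-p^{-10\ell}(2p)^\ell\sum_Af_A^2$. Evaluation at $(1,\ldots,1)$ contributes only non-negative terms, and those with $i=\ell$ add up to at least $p^{-5\ell}\sum_Af_A^2$. Hence $\pE f^2\ge0$.
\end{proof}

\section{Positivity}\label{sec:pos}
To prove Proposition~\ref{prop:pos} we subdivide the edges of $H$, so that they can be cut in half. Let $K$ be an integer which will tend to infinity with everything else fixed. Repeat each coordinate of $u_i$ exactly $K$ times and multiply by $\sqrt{\lambda/K}$. This gives vectors $\phi_i\in\R^{nK}$ with $\langle\phi_i,\phi_j\rangle=t_{ij}$. Call the $p$ column indices \emph{sites} and the $nK$ coordinates \emph{links}. Both are \emph{nodes}. A site has cost $J$ and a link has cost $1$, and $\omega(\cdot)$ denotes the total cost of a set of nodes.

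A \emph{ribbon} $\alpha$ from $U$ to $V$ consists of sets of nodes $U,V\subseteq N$ and a simple bipartite graph between the sites and the links of $N$, such that
\begin{enumerate}
\item[(R1)] every link $r\in N$ has degree $2-1_{r\in U}-1_{r\in V}$;
\item[(R2)] every site in $N\setminus(U\cup V)$ has degree at least $J$.
\end{enumerate}
We write $N_\alpha,U_\alpha,V_\alpha$ when needed. The transpose $\alpha^\top$ exchanges $U$ and $V$. The \emph{order} of $\alpha$ is $k=|N\setminus U|+|N\setminus V|$. Let $k'$ be the same count restricted to sites. With a formal variable $\xi$, let $[\alpha]$ be the matrix, indexed by sets of nodes, whose only nonzero entry is
\[
[\alpha]_{U,V}=\xi^k\,q^{k'/2}\prod_{\text{edges }(i,r)}\phi_i(r).
\]
Put $M=\sum_\alpha[\alpha]$. If $A$ and $B$ are sets of sites, a ribbon from $A$ to $B$ is a loopless multigraph whose edges are subdivided by distinct links. Distinctness has a vanishing effect as $K\to\infty$. So at $\xi=1$,
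\begin{equation}\label{eq:LM}
\cL(z_Az_B)=\lim_{K\to\infty}\ q^{(|A|+|B|)/2}\sum_{\alpha\text{ with at most }T\text{ links}}[\alpha]_{A,B}.
\end{equation}

A \emph{target} in a ribbon is a set $W$ with $V\subseteq W\subseteq N$ such that $W\setminus V$ consists of sites. The target is $V$ unless another is named. A \emph{separation} is a pair $(N_1,N_2)$ with $N_1\cup N_2=N$, $U\subseteq N_1$ and $W\subseteq N_2$, such that every edge lies inside $N_1$ or inside $N_2$. Its cost is $\omega(N_1\cap N_2)=\omega(N_1)+\omega(N_2)-\omega(N)$. Separations form a lattice, with meet $(N_1\cap N_1',N_2\cup N_2')$ and join $(N_1\cup N_1',N_2\cap N_2')$. The costs of two separations have the same sum as the costs of their meet and join. Hence the separations of minimum cost form a sublattice, which has a least element.

We record one consequence of minimality:
\begin{equation}\label{eq:deg}
\text{in a minimum separation, a site }i\in(N_1\cap N_2)\setminus(U\cap W)\text{ has degree at least }J.
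\end{equation}
Indeed, if $i\notin U$, remove $i$ from $N_1$ and add its neighbors to $N_2$. This gives a separation, and increases the cost by at most $\deg(i)-J$. The case $i\notin W$ is symmetric.

A ribbon is \emph{left} if $(N,V)$ is its only minimum separation. It is \emph{tight} for a target if $(U,N)$ is a minimum separation for that target. It is \emph{middle} if it and its transpose are tight. When $N_\sigma\cap N_\beta=V_\sigma=U_\beta$, let $\sigma\circ\beta$ be the union of the two graphs, regarded as going from $U_\sigma$ to $V_\beta$.

\begin{proposition}\label{prop:split}
\begin{enumerate}
\item[(i)] If $\sigma$ is left, then $\sigma\circ\beta$ is a ribbon and $[\sigma\circ\beta]=[\sigma][\beta]$. For any target in $\beta$, the minimum separations of $\sigma\circ\beta$ are exactly the pairs $(N_\sigma\cup N_1,N_2)$, where $(N_1,N_2)$ is a minimum separation of $\beta$, and the costs agree. In particular $\sigma\circ\beta$ is left if and only if $\beta$ is left.
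\item[(ii)] A ribbon with a target $W$ has a unique expression $\sigma\circ\beta$ in which $\sigma$ is left, $W\subseteq N_\beta$, and $\beta$ is tight for $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider a link $r\in N_1\cap N_2$ in a minimum separation. It cannot be removed from $N_1$, so it belongs to $U$ or has a neighbor outside $N_2$. Likewise it belongs to $V$ or has a neighbor outside $N_1$. By (R1), exactly one alternative holds on each side and $r$ has no other neighbors. So $N_1\cap N_2$ spans no edge. The induced graphs on $N_1$ and $N_2$ are then ribbons, from $U$ to $N_1\cap N_2$ and from $N_1\cap N_2$ to $V$.

(i) Since $V_\sigma$ spans no edge of $\sigma$, the two graphs share no edge, and (R1) holds for the union. Condition (R2) follows from (\ref{eq:deg}) applied to $\sigma$. The counts $k$ and $k'$ are additive, so the matrices multiply.

Let $\Sigma_0=(N_\sigma,N_\beta)$ and let $\Sigma$ be any separation of the union. The separations below $\Sigma_0$ correspond to the separations of $\sigma$, and those above $\Sigma_0$ to the separations of $\beta$, with the same costs. As $\sigma$ is left, $\Sigma\wedge\Sigma_0$ costs strictly more than $\Sigma_0$ unless $\Sigma\ge\Sigma_0$. When it does, $\Sigma\vee\Sigma_0$ costs strictly less than $\Sigma$. So all minimum separations lie above $\Sigma_0$.

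(ii) Split the ribbon at its least minimum separation. By the correspondence just described, the first part is left and the second is tight for $W$. By (i), in any such expression $(N_\sigma,N_\beta)$ is the least minimum separation, which proves uniqueness.
\end{proof}

A \emph{chain} $\tau$ is a sequence of ribbons, called its pieces, in which the set $V$ of each piece is the set $U$ of the next. No disjointness is required. Its order is the sum of the orders, $N_\tau$ is the union of the node sets, and $[\tau]$ is the product of the matrices. For a chain $\gamma\tau\gamma'^\top$ with $\gamma,\gamma'$ left, define the \emph{overlaps}
\[
Y=(N_\gamma\setminus V_\gamma)\cap(N_\tau\cup N_{\gamma'}),\qquad
Y'=(N_{\gamma'}\setminus V_{\gamma'})\cap(N_\tau\cup N_\gamma).
\]
Call it \emph{clean} if both are empty. Let $\cT_0$ be the set of middle ribbons. Let $\cT_{j+1}$ consist of the chains $\gamma\tau\gamma'^\top$ such that $\tau\in\cT_j$, the set $Y\cup Y'$ is a nonempty set of sites, and $\gamma,\gamma'$ are left and are tight for $V_\gamma\cup Y$ and $V_{\gamma'}\cup Y'$, respectively. Each $\cT_j$ is closed under transposition, and its chains have order at least $j$. We can therefore define the formal series
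\[
L=\sum_{\sigma\text{ left}}[\sigma],\qquad Q_j=\sum_{\tau\in\cT_j}[\tau],\qquad Q=\sum_{j\ge0}(-1)^jQ_j .
\]
The ribbons of order zero are those with $N=U=V$. Hence $Q=I+X$, where $X$ is symmetric and has no constant term.

\begin{proposition}\label{prop:factor}
We have $LQL^\top=M+\sum_j(-1)^jR_j$. Here $R_j$ is the sum of $[\sigma\tau\sigma'^\top]$ over the chains with $\sigma,\sigma'$ left and $\tau\in\cT_j$ whose overlaps contain a link.
\end{proposition}

\begin{proof}
Let $C_j$ be the corresponding sum over clean chains. By Proposition~\ref{prop:split}(ii), a ribbon is uniquely $\sigma\circ\beta$ with $\sigma$ left and $\beta$ tight, and $\beta^\top$ is uniquely $\sigma'\circ\tau^\top$ with $\sigma'$ left and $\tau^\top$ tight. By part (i), $\beta$ and $\tau$ have the same minimum cost, so $\beta$ is tight if and only if $\tau$ is. Thus $M=C_0$.

Next consider a chain $\sigma\tau\sigma'^\top$ with $\tau\in\cT_j$ for which $Y\cup Y'$ is a nonempty set of sites. Split $\sigma=\sigma_1\circ\gamma$ for the target $V_\sigma\cup Y$, and $\sigma'=\sigma_1'\circ\gamma'$ for the target $V_{\sigma'}\cup Y'$. All four ribbons are left. The nodes of $N_\sigma\setminus N_\gamma$ do not appear in $\tau$ or $\sigma'$, and similarly on the other side. So $\gamma\tau\gamma'^\top$ has the same overlaps $Y,Y'$ and belongs to $\cT_{j+1}$, and $\sigma_1(\gamma\tau\gamma'^\top)\sigma_1'^\top$ is clean. Conversely, given a clean chain of this form, $\sigma_1\circ\gamma$ and $\sigma_1'\circ\gamma'$ are left ribbons with the same overlaps around $\tau$ as $\gamma$ and $\gamma'$. By the uniqueness in Proposition~\ref{prop:split}(ii) the two operations are inverse to each other. Hence $LQ_jL^\top=C_j+C_{j+1}+R_j$, and the alternating sum telescopes.
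\end{proof}

We will take the formal square root of $I+X$. This leads to chains
\begin{equation}\label{eq:chain}
\sigma\,\tau_1\cdots\tau_j\,\sigma'^\top\qquad(j\ge0)
\end{equation}
from a set of sites $A$ to a set of sites $B$, where $\sigma,\sigma'$ are left and each $\tau_i\in\cT_0\cup\cT_1\cup\cdots$ has positive order. Take disjoint copies of the pieces, and identify the set $V$ of each with the set $U$ of the next. The vertices of the resulting graph are called \emph{occurrences} of nodes. A node may have several occurrences, which occupy disjoint runs of consecutive pieces. By (R1), every occurrence of a link has exactly two edges. Call it a \emph{loop} if both edges lead to occurrences of the same site.

Let $v$ and $b$ be the numbers of occurrences of sites and of links. Let $v-g$ be the number of distinct sites, and let $h$ be the number of loops. Loops are dangerous, since each carries the large factor $t_{ii}$. The next proposition shows that they are paid for by repeated sites, each of which saves a factor $p$.

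\begin{proposition}\label{prop:loops}
Every chain (\ref{eq:chain}) satisfies $v\le2b/J+|A|+|B|+g$ and $h\le2Jg$.
\end{proposition}

\begin{proof}
Every piece except the last is left, or middle, or of the form $\gamma'^\top$ with an associated overlap $Y'$. A site of $Y'$ has an occurrence which begins in $\gamma'^\top$, and it also has an earlier one. Hence $\sum|Y'|\le g$, the sum being over all such pieces.

Apart from the initial copy of $A$, every occurrence of a site belongs to $N\setminus U$ in the piece where it begins. If it is outside $V$ there, it has degree at least $J$ by (R2). If it is in $V$, it has degree at least $J$ by (\ref{eq:deg}), unless it belongs to $Y'$ or the piece is the last one. So at most $|A|+|B|+g$ occurrences of sites have degree less than $J$. The degrees of all occurrences of sites add up to $2b$, which gives the first inequality.

The two edges of a loop lie in different pieces. Charge the loop to the earlier of the two. Given a piece other than the last, let $P$ be the set of its sites which appear in a later piece, and let $E$ be the set of links in $V$ adjacent to $P$ in this piece. At most $|E|$ loops are charged to it. The links of $E$ have degree one and are not in $U$, so $(N\setminus E,\ V\cup P)$ is a separation. Its cost is $\omega(V)+J|P\setminus V|-|E|$.

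In a left or middle piece the minimum cost is $\omega(V)$, so $|E|\le J|P\setminus V|$. In a piece $\gamma'^\top$ the minimum cost is $\omega(U)$, and tightness gives $\omega(V)\le\omega(U)+J|Y'|$. So there $|E|\le J|P\setminus V|+J|Y'|$. Finally, a site of $P\setminus V$ marks the end of an occurrence which is not the last occurrence of that site, so $\sum|P\setminus V|\le g$. Summing over the pieces gives $h\le2Jg$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pos}]
Let $F=L\sum_{j\ge0}\binom{1/2}{j}X^j$, so that $FF^\top=LQL^\top$ as formal series. Let $F_T$ be the real matrix obtained by keeping the powers of $\xi$ up to $\xi^T$ and setting $\xi=1$. The matrix $F_TF_T^\top$ is positive semidefinite. So it suffices to show, for sets of sites $A,B$ of size at most $2D$, that
\begin{equation}\label{eq:entry}
\limsup_{K\to\infty}\Big|\cL(z_Az_B)-q^{(|A|+|B|)/2}(F_TF_T^\top)_{A,B}\Big|\le p^{-9D}.
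\end{equation}

Say that two chains (\ref{eq:chain}), with their divisions into $\sigma,\tau_1,\ldots,\tau_j,\sigma'$, have the same \emph{type} if they differ by a permutation of the links and of the sites outside $A\cup B$. The number of types of a given order is bounded independently of $K$. If some link has two occurrences, the type contains $O(K^{b-1})$ chains, each of weight $O(K^{-b})$, and its contribution tends to zero. This disposes of the terms $R_j$. By (\ref{eq:LM}) and Proposition~\ref{prop:factor}, all terms of order at most $T$ in (\ref{eq:entry}) therefore cancel in the limit.

By Proposition~\ref{prop:loops}, the order of a chain (\ref{eq:chain}) is
\begin{equation}\label{eq:order}
k=2v+2b-|A|-|B|\le4(b+g)+4D .
\end{equation}
The remaining terms of $F_TF_T^\top$ are chains (\ref{eq:chain}) of order $T<k\le2T$. Their coefficients depend only on the type and have magnitude at most $k+1$. The remaining terms of (\ref{eq:LM}) are ribbons, which we regard as clean chains (\ref{eq:chain}). They have $g=0$ and $b\le T$, so their order is at most $5T$.

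Consider a type in which no link is repeated. Summing over injective renamings of its nodes counts each of its chains the same positive number of times. There are at most $p^{v-g}$ renamings of the sites. For each of them, the sum over the renamings of the links of the product of the edge weights tends to a product of $b$ factors $t_{ij}$, of which $h$ have $i=j$. By (\ref{eq:par}), Proposition~\ref{prop:loops} and (\ref{eq:order}), the limiting total weight of the type, multiplied by $q^{(|A|+|B|)/2}$, has magnitude at most
\begin{align*}
p^{v-g}q^v\theta^bn^h
&\le(4n)^{4D}\big((4n)^{2/J}\theta\big)^b\Big(\frac{4n^{2J+1}}{p}\Big)^g\\
&\le(4n)^{4D}\theta^{(b+g)/2}\ \le\ p^D\theta^{k/8}.
\end{align*}

It remains to count the types of order $k>T$. Such a chain has $v+b\le k$ occurrences. It has at most $3k+2$ pieces, since a chain of positive order in $\cT_i$ has $2i+1$ pieces and order at least $\max(i,1)$. A type is determined by the division of the pieces, the kind and the first and last piece of each occurrence, the two neighbors of each occurrence of a link, and the equalities among the occurrences and the elements of $A\cup B$. So there are $k^{O(k)}$ types, with an absolute implied constant. For $k\le5T$, our choice of $c$ makes this number, multiplied by the coefficients, at most $\theta^{-k/50}$. The left side of (\ref{eq:entry}) is therefore at most
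\[
p^D\sum_{k>T}\theta^{k/8-k/50}\le p^D\theta^{T/10}\le p^{-9D}.\qedhere
\]
\end{proof}

\section{The polylogarithmic regime}
When $\log p$ is much larger than $\ell$, the Gibbs weights can be used without correction. The interaction can also be made stronger, which accounts for the factor $\log p$ in Theorem~\ref{thm:polylog}.

\begin{proof}[Proof of Theorem~\ref{thm:polylog}]
Recall that we may assume $\mu\le2/\sqrt s$. RIP implies $s\le n$, and the hypothesis gives $s\ge1/c$. So $\mu\le1/2$, and $p\le3^n$ by the volume bound. Put
\[
r=\frac{\log p}{\log n},\qquad d=\lfloor r/10\rfloor\le n,\qquad\lambda=\frac{8n}{s},\qquad\pi=\pi_0 .
\]
The hypothesis gives $\ell\log n\le cr$ and $\kappa=m^2\lambda\mu\le64c^2r$. For small $c$ we then have $\kappa^d/d!\le(e\kappa/d)^d\le e^{-r/2}$. Also $\ell^2(\lambda\ell^2)^d/p\le n^{3d+2}/p\le e^{-r/2}$. Hence
\[
\eta:=12e^{4\kappa}\Big(\frac{\kappa^d}{d!}+\frac{\ell^2(\lambda\ell^2)^d}{p}\Big)\le e^{-r/4}\le s^{-m}.
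\]
Proposition~\ref{prop:mean} gives $\rho(\pi)\ge4/s-\eta>1/(s-1)$.

Now let $f=\sum_{|A|=\ell}f_Az_A$. Partition $\mathbf S$ at random into sets $A,B,C,C'$ of sizes $\ell-j,\ell-j,j,j$, and put $\Gamma_j=\E f_{A\cup C}f_{B\cup C}$. By (\ref{eq:marg}),
\[
\pE f^2/\pE1=\sum_{j=0}^\ell w_j\Gamma_j ,
\]
where $w_j$ counts the ordered pairs of $\ell$-subsets of an $s$-set which meet in $j$ elements. Here $w_\ell\ge1$, $\sum_jw_j\le s^m$ and $\Gamma_\ell\ge0$. So (\ref{eq:goal}) follows once we show that $\Gamma_j\ge-\eta\Gamma_\ell$ for $j<\ell$.

Condition on $C$ and $C'$, and write $u_A=\sum_{i\in A}u_i$. The law of $(A,B)$ is proportional to $h(A)h(B)\Psi(A,B)$, where
\[
h(A)=e^{t(A\cup C\cup C')-t(C\cup C')},\qquad\Psi(A,B)=e^{\lambda\langle u_A,u_B\rangle}1_{A\cap B=\emptyset}.
\]
All nonzero values of $h$ and $\Psi$ lie in $[e^{-\kappa},e^\kappa]$. Let $\E_0$ denote the average over independent uniform $(\ell-j)$-subsets $A,B$ of $[p]\setminus(C\cup C')$, and put $\varphi(A)=f_{A\cup C}h(A)$.

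The kernel $\sum_{k<d}(\lambda\langle u_A,u_B\rangle)^k/k!$ is positive semidefinite. On disjoint pairs it differs from $\Psi$ by at most $e^\kappa\kappa^d/d!$. On the other pairs, which form a fraction at most $2\ell^2/p$ of each row, it differs by at most $e(\lambda\ell^2)^d$. The norm of a symmetric matrix is at most its largest absolute row sum, so
\[
\E_0\,\varphi(A)\varphi(B)\Psi(A,B)\ge-\tfrac12\eta e^{-3\kappa}\,\E_0\,\varphi(A)^2\ge-\eta\,\E_0\,f_{A\cup C}^2\,h(A)h(B)\Psi(A,B).
\]
Normalizing and averaging over $C,C'$ gives $\Gamma_j\ge-\eta\,\E f_{A\cup C}^2=-\eta\Gamma_\ell$.
\end{proof}

Gamarnik~\cite{Gam} asked for explicit matrices with $s$ of order $\sqrt n$ and $n$ polylogarithmic in $p$. By Theorem~\ref{thm:polylog}, if $n\le(\log p)^{4-\epsilon}$ then no such family has certificates of polynomial size.

We end with what is not proved here. The theorems do not exclude an explicit construction. They show that, in the ranges above, its analysis cannot be a short sum-of-squares argument. They say nothing when $p$ is a small power of $n$, which is where the constructions of~\cite{BDFKK,KM} lie. They concern the upper half of RIP, and so do not restrict sparse recovery guarantees which avoid it. Finally, for arbitrary matrices we obtain the exponent $2/3$ rather than $1/2$. By Theorem~\ref{thm:main}(a), a matrix with a low degree certificate between these exponents would need coherence polynomially larger than $n^{-1/2}$ on every set of $n^C$ columns, for a suitable constant $C$. We do not know whether RIP matrices of this kind exist at all polynomial widths. It would also be interesting to know whether a lower bound like ours holds for certifying that a graph is Ramsey.

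\end{document}
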